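\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bb}{\boldsymbol{\beta}}
\newcommand{\tcov}{\tau_{\mathrm{cov}}}
\newcommand{\thit}{\tau_{\mathrm{hit}}}

\title{An exact formula and a comparison principle\\ for cover times of directed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the cover time of the random walk on an arbitrary finite directed graph, or of an arbitrary finite Markov chain. We prove that its expectation is exactly the value of a zero-sum game whose payoffs are sums of expected hitting times. In other words, Matthews' method loses nothing if its random order is generated by the time-reversed walk. Consequently, if the hitting times of one chain are at most $L$ times those of another, then so is its expected cover time, from every starting vertex. Similarly, the probability that a transient chain visits all points of a set is a monotone function of the pairwise hitting probabilities. We give three applications: a Gaussian concentration inequality with optimal constants for the square root of the cover time of any chain; Rayleigh monotonicity for cover-and-return times; and a deterministic quasi-polynomial approximation scheme for the cover time of any digraph from any starting vertex.
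\end{abstract}

\section{Introduction}

\subsection{Cover times of directed graphs}

The cover time is the number of steps that a random walk needs to visit every vertex. For directed graphs it has mostly been studied one model at a time. Cooper and Frieze~\cite{CF} found its asymptotic value for strongly connected Erd\H os--R\'enyi digraphs. For the directed configuration model with bounded degrees, Caputo and Quattropani~\cite{CQ} proved that it is linear up to a polylogarithmic factor when all degrees are at least $2$. Cai and Perarnau~\cite{CP} showed that it becomes $n^{1+C+o(1)}$, with an explicit $C$, when small in-degrees are allowed.

Such proofs have two steps. The first is to estimate the stationary distribution and the time needed to hit a single vertex. The second is to pass from single vertices to all of them. This is done either by an argument tailored to the model or, as in~\cite{CP}, by the inequality of Matthews~\cite{Mat}, which may lose a factor $\log n$.

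For undirected graphs there is a general theory of the second step. Kahn, Kim, Lov\'asz and Vu~\cite{KKLV} reduced the loss to $O((\log\log n)^2)$. Ding, Lee and Peres~\cite{DLP} reduced it to a constant by relating the cover time to the maximum of the Gaussian free field. They deduced a comparison theorem: if the commute times of one graph are at most $L$ times those of another, then its cover time is at most $O(L)$ times as large. Building on work of Ding~\cite{Ding}, Zhai~\cite{Zhai} proved exponential concentration, and showed that the Gaussian formula is asymptotically exact when hitting times are negligible compared with the cover time.

That theory depends on reversibility. The directed cycle and the complete graph have comparable commute times, but their cover times differ by a factor of order $\log n$. For non-reversible chains there are general upper bounds (see Ding and Anantharam~\cite{DA}) and a qualitative concentration theorem of Aldous~\cite{Ald}. We know of no earlier comparison theorem for them, even up to a constant factor.

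In this paper we show that the second step never has to lose anything. For every digraph, the expected hitting times up to a factor $1\pm\varepsilon$ determine the expected cover time up to the same factor. To our knowledge this is new for undirected graphs as well.

\subsection{Notation and results}

Let $(Z_t)_{t\ge0}$ be a Markov chain on a finite set $V$, with transition matrix $P$ and a unique closed communicating class $V_0$. The main example is the simple random walk on a digraph with a unique closed strongly connected component. The stationary distribution $\pi$ is supported on $V_0$. The \emph{reversed walk} is the chain on $V_0$ with transition matrix $\hat P(u,v)=\pi(v)P(v,u)/\pi(u)$.

For $u\in V$, $v\in V_0$ and a non-empty set $U\subseteq V_0$, let
\[
\tau_v=\inf\{t\ge0:Z_t=v\},\qquad H(u,v)=\E_u[\tau_v],\qquad C_U=\max_{v\in U}\tau_v .
\]
The usual hitting and cover times are $\thit=\max_{u,v}H(u,v)$ and $\tcov=\max_z\E_z[C_{V_0}]$.

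Let $\alpha$ and $\beta$ be two linear orders of $U$. Their \emph{front} is the set of $v\in U$ such that no vertex is later than $v$ in both orders. We list the front of $(\alpha,\beta)$ as $v_1,\dots,v_k$, increasing in $\beta$. This list is decreasing in $\alpha$, so $v_1$ is the last vertex of $\alpha$ and $v_k$ is the last vertex of $\beta$. For $z\in V$, define
\begin{equation}\label{eq:ell}
\ell_z(\alpha,\beta)=H(z,v_1)+\sum_{i=1}^{k-1}H(v_i,v_{i+1}).
\end{equation}

This is the payoff of a game between a hider, who chooses $\alpha$, and a seeker, who chooses $\beta$. The seeker deletes the vertices of $U$ in the order $\beta$ until one is left. The hider sets out from $z$ and always occupies the surviving vertex that is latest in $\alpha$. Her successive positions are $v_1,\dots,v_k$, and she pays $H(u,v)$ to move from $u$ to $v$.

We write random orders in bold. Let $\bb_z$ be the order in which the walk started at $z$ first visits the vertices of $U$. Let $\ba_*$ be the order in which the reversed walk, started from $\pi$, first visits them. The main theorem says that these are optimal strategies, and that each makes the opponent's choice irrelevant.

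\begin{thm}[Exact formula]\label{thm:main}
For every $z\in V$, every non-empty $U\subseteq V_0$ and all orders $\alpha,\beta$ of $U$,
\begin{equation}\label{eq:equalise}
\E[\ell_z(\alpha,\bb_z)]=\E_z[C_U]=\E[\ell_z(\ba_*,\beta)].
\end{equation}
Hence, with $\ba$ and $\bb$ ranging over all random orders of $U$,
\begin{equation}\label{eq:minimax}
\E_z[C_U]=\min_{\ba}\max_{\beta}\E[\ell_z(\ba,\beta)]=\max_{\bb}\min_{\alpha}\E[\ell_z(\alpha,\bb)].
\end{equation}
\end{thm}

The chain enters the right-hand side of~\eqref{eq:minimax} only through $H$, and does so monotonically. In the following statements, primes refer to a second chain, whose state space may be different.

\begin{thm}[Comparison principle]\label{thm:comp}
Consider two chains that share a state $z$ and whose closed classes both contain $U$. If $L>0$ and $H(u,v)\le L\,H'(u,v)$ for all $u\in U\cup\{z\}$ and $v\in U$, then
\[
\E_z[C_U]\le L\,\E'_z[C_U].
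\]
In particular, for irreducible chains on the same set, $H\le L H'$ implies $\tcov\le L\,\tcov'$.
\end{thm}

\begin{rem}[Relation to earlier work]
The first equality in~\eqref{eq:equalise} is Matthews' argument~\cite{Mat}; see also~\cite{AF,KKLV}. He takes $\ba$ uniform, so that the expected size of the front is $1+\frac12+\dots+\frac1{|U|}$ for every $\beta$, and bounds each term of~\eqref{eq:ell} separately. The new statement is the second equality. For undirected graphs, Aghazadeh~\cite{Agh} recently expressed the Laplacian of $z\mapsto\E_z[C_V]$ through the law of the last vertex discovered. That identity is equivalent to the way the second equality depends on $z$. The game itself is a relative of the metrical task systems of Borodin, Linial and Saks~\cite{BLS}.
\end{rem}

The same principle holds for probabilities, with products in place of sums.

\begin{thm}[Covering probabilities]\label{thm:prob}
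Consider a Markov chain on a countable set, possibly with killing, a state $z$ and a finite non-empty set $U$ of transient states. Suppose that $p(u,v)=\Pb_u(\tau_v<\infty)$ is positive for all $u\in U\cup\{z\}$ and $v\in U$. Let $w_z(\alpha,\beta)=p(z,v_1)\prod_{i<k}p(v_i,v_{i+1})$. Then
\[
\frac{1}{\Pb_z(C_U<\infty)}=\min_{\ba}\max_{\beta}\E\left[\frac1{w_z(\ba,\beta)}\right].
\]
In particular, if a second such chain has $p'(u,v)\ge p(u,v)$ for all these pairs, then $\Pb'_z(C_U<\infty)\ge\Pb_z(C_U<\infty)$.
\end{thm}

Killing a finite chain with probability $1-s$ before each step, for $0<s<1$, shows that $\E_z[s^{C_U}]$ is a monotone function of the numbers $\E_u[s^{\tau_v}]$.

Theorems~\ref{thm:comp} and~\ref{thm:prob} do for cover times what the Sudakov--Fernique and Slepian inequalities do for Gaussian maxima. Our first application is the counterpart of Gaussian concentration.

\begin{thm}[Concentration]\label{thm:conc}
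In the setting of Theorem~\ref{thm:main}, let $m=\E_z[C_U]$ and $h=\max_{u\in V,\,v\in U}H(u,v)$, and suppose that $m>0$. For every real $\lambda<1/h$,
\begin{equation}\label{eq:mgf}
\E_z[e^{\lambda C_U}]\le\exp\left(\frac{\lambda m}{1-\lambda h}\right).
\end{equation}
Consequently $\operatorname{Var}_z(C_U)\le2hm$ and, for every $x>0$,
\[
\Pb_z\big(\sqrt{C_U}\ge\sqrt m+x\sqrt h\big)\le e^{-x^2},\qquad
\Pb_z\big(\sqrt{C_U}\le\sqrt m-x\sqrt h\big)\le e^{-x^2}.
\]
\end{thm}

For reversible chains, Zhai~\cite{Zhai} proved tail bounds of this shape with unspecified constants, centred at the Gaussian formula. Theorem~\ref{thm:conc} needs no reversibility, and its constants are optimal (Remark~\ref{rem:sharp}).

For an irreducible chain, let $\kappa(u,v)=H(u,v)+H(v,u)$ be the commute time, and let $C^+=\min\{t\ge C_V:Z_t=Z_0\}$ be the \emph{cover-and-return time}. The second application is an exact form of the comparison theorem of~\cite{DLP}.

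\begin{thm}[Rayleigh monotonicity]\label{thm:ray}
Let $P$ and $P'$ be irreducible on $V$, with $P'$ reversible, and suppose that $\kappa\le L\kappa'$. For every $z\in V$ we have $\E_z[C^+]\le L\,\E'_z[C^+]$ if $P$ is reversible, and $\E_z[C^+]\le2L\,\E'_z[C^+]$ in general. In particular:
\begin{itemize}
\item[(i)] for the walk on a connected network with conductances $c$, the ratio $\E_z[C^+]/\sum_{u,v}c(u,v)$ is a non-increasing function of each conductance;
\item[(ii)] the expected cover-and-return time of a connected Eulerian digraph is at most twice that of its underlying undirected multigraph.
\end{itemize}
\end{thm}

\begin{rem}[Adding an edge]
By (i), adding an edge to a connected graph with edge set $E$ multiplies $\E_z[C^+]$ by at most $1+1/|E|$. Since $\tcov\le\max_z\E_z[C^+]\le2\tcov$, it multiplies $\tcov$ by at most $2+2/|E|$. Barlow, Ding, Nachmias and Peres~\cite{BDNP} obtained the factor $4$.
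\end{rem}

The third application is algorithmic. Computing expected cover times exactly is $\#$P-hard~\cite{Agh}. For reversible chains, deterministic polynomial time gives a constant factor from the worst starting vertex~\cite{DLP} and a polylogarithmic factor from a prescribed one~\cite{FR}. There are approximation schemes for trees~\cite{FZ} and for undirected graphs with $\thit=o(\tcov)$~\cite{Meka,Zhai}. On a digraph even simulation can fail, because the expectation may be carried by exponentially rare trajectories.

\begin{thm}[Approximation]\label{thm:alg}
Let $P$ be a rational transition matrix on $n$ states with a unique closed class $V_0$, written with $N$ bits. Given $z\in V$, a non-empty $U\subseteq V_0$ and $\varepsilon\in(0,1/2)$, the number $\E_z[C_U]$ can be computed within a factor $1\pm\varepsilon$
\begin{itemize}
\item[(i)] with probability at least $3/4$, by a randomised algorithm in time $(N/\varepsilon)^{O(1)}$;
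\item[(ii)] by a deterministic algorithm in time $N^{O(1)}\exp\big((\log(n/\varepsilon))^{O(1)}\big)$.
\end{itemize}
\end{thm}

We do not know whether (ii) can be achieved in polynomial time.

\section{Outline of the proof}

Suppose that the seeker deletes vertices as the walk discovers them. When the hider is driven from $u$ to $v$, the walk is at $u$ and needs $H(u,v)$ steps on average to reach her again. So her expected payment is the expected cover time, whichever order she chose. Section~\ref{sec:order} records this identity and its multiplicative form.

The main observation is that the front is symmetric: exchanging $\alpha$ and $\beta$ only reverses the list $v_1,\dots,v_k$. Moreover, the $H$-length of a path equals the length of the opposite path for the reversed walk, apart from terms at the two ends. We may therefore apply Matthews' identity a second time, to the reversed walk and with the roles of the players exchanged. Starting that walk from $\pi$ cancels the end term that depends on $\beta$. It follows that the expected payment under $\ba_*$ does not depend on $\beta$. This is carried out in Section~\ref{sec:rev}.

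For example, take the directed triangle $0\to1\to2\to0$ and $z=0$. Under $\ba_*$ the hider starts at a uniform vertex and always moves on to the next surviving one. Against $\beta=(0,1,2)$ she pays $2$ from each starting point. Against $\beta=(0,2,1)$ she pays $1$, $1$ or $4$. Both averages equal the cover time.

The applications in Section~\ref{sec:app} use this indifference in two ways. For concentration, averaging over $\ba_*$ replaces the random length of the front by its mean. For the algorithms, we choose $\beta$ so that no move of the hider is too expensive.

\section{Covering in a prescribed order}\label{sec:order}

In this section the chain may have a countable state space and may be killed. It starts from a law $\mu$, and $U$ is a finite non-empty set of states. We write $H(\mu,v)=\E_\mu[\tau_v]$. For a fixed real $\lambda$, let
\[
\varphi(u,v)=\E_u\big[e^{\lambda\tau_v}\one_{\tau_v<\infty}\big],
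\]
and define $\varphi(\mu,v)$ in the same way. The next lemma is Matthews' argument~\cite{Mat}, stopped before any estimate is made.

\begin{lemma}\label{lem:mat}
Fix an order $\alpha$ of $U$. On $\{C_U<\infty\}$, let $\bb$ be the order of first visits to $U$ and let $v_1,\dots,v_k$ be the front of $(\alpha,\bb)$.
\begin{itemize}
\item[(i)] If $H(\mu,v)$ and $H(u,v)$ are finite for all $u,v\in U$, then
\[
\E_\mu[C_U]=\E_\mu\Big[H(\mu,v_1)+\sum_{i<k}H(v_i,v_{i+1})\Big].
\]
\item[(ii)] If $\varphi(\mu,v)$ and $\varphi(u,v)$ are positive and finite for all $u,v\in U$, then
\[
\E_\mu\left[\frac{e^{\lambda C_U}\,\one_{C_U<\infty}}{\varphi(\mu,v_1)\prod_{i<k}\varphi(v_i,v_{i+1})}\right]=1 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
List $U$ as $u_1,\dots,u_r$, from the last vertex of $\alpha$ to the first. Consider the stopping times $S_j=\max_{i\le j}\tau_{u_i}$, so that $S_r=C_U$. For $j\ge2$ let $A_j=\{S_{j-1}<\tau_{u_j}\}$. This event is determined by the walk up to time $S_{j-1}$.

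On $\{C_U<\infty\}$, the front consists of $u_1$ and of the $u_j$ for which $A_j$ occurs, listed by increasing $j$. When $A_j$ occurs, the front vertex preceding $u_j$ is $Z_{S_{j-1}}$. Outside $A_j$ we have $S_j=S_{j-1}$. On $A_j$, the strong Markov property shows that, given the walk up to time $S_{j-1}$, the increment $S_j-S_{j-1}$ is distributed as the hitting time of $u_j$ from $Z_{S_{j-1}}$. Hence
\[
\E_\mu[S_r]=H(\mu,u_1)+\sum_{j=2}^r\E_\mu\big[\one_{A_j}H(Z_{S_{j-1}},u_j)\big],
\]
which is (i).

For (ii), let $R_1=e^{\lambda S_1}\one_{S_1<\infty}/\varphi(\mu,u_1)$. For $j\ge2$, let
\[
R_j=\frac{e^{\lambda(S_j-S_{j-1})}\one_{S_j<\infty}}{\varphi(Z_{S_{j-1}},u_j)}\quad\text{on }A_j,
\qquad R_j=1\quad\text{otherwise}.
\]
Then $\E_\mu[R_1]=1$. For $j\geq 2$, the variable $R_j$ has conditional mean $1$ given the walk up to time $S_{j-1}$, which determines $R_1,\dots,R_{j-1}$. So $\E_\mu[R_1\cdots R_r]=1$. This product is the random variable in (ii).
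\end{proof}

\section{Reversing the walk}\label{sec:rev}

\subsection{Hitting times of the reversed walk}

Hats denote quantities of the reversed walk. The following lemma is a form of the classical cycle-reversing identity; see~\cite{CTW,AF}.

\begin{lemma}\label{lem:rev}
For all $u,v\in V_0$, we have $\hat H(\pi,v)=H(\pi,v)$ and
\begin{equation}\label{eq:pair}
\hat H(v,u)=H(u,v)+H(\pi,u)-H(\pi,v).
\end{equation}
Hence, for every sequence $v_1,\dots,v_k$ in $V_0$,
\begin{equation}\label{eq:path}
\hat H(\pi,v_k)+\sum_{i<k}\hat H(v_{i+1},v_i)=H(\pi,v_1)+\sum_{i<k}H(v_i,v_{i+1}).
\end{equation}
\end{lemma}

\begin{proof}
We work in $\ell^2(V_0,\pi)$, where $\hat P$ is the adjoint of $P$. The function $(I-P)H(\cdot,v)$ equals $1$ away from $v$, by conditioning on the first step, and it has mean zero under $\pi$. So
\begin{equation}\label{eq:poisson}
(I-P)H(\cdot,v)=1-\one_v/\pi(v),
\end{equation}
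and the same holds for $\hat P$ and $\hat H$. Therefore
\[
\hat H(\pi,u)-\hat H(v,u)
=\big\langle\hat H(\cdot,u),(I-P)H(\cdot,v)\big\rangle
=\big\langle(I-\hat P)\hat H(\cdot,u),H(\cdot,v)\big\rangle
=H(\pi,v)-H(u,v).
\]
Taking $u=v$ gives the first claim, and then~\eqref{eq:pair} follows. Summing~\eqref{eq:pair} along the sequence gives~\eqref{eq:path}.
\end{proof}

\subsection{The proofs of Theorems~\ref{thm:main} and~\ref{thm:comp}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first equality in~\eqref{eq:equalise} is Lemma~\ref{lem:mat}(i) for the walk started at $z$.

For the second, fix $\beta$ and let $v_1,\dots,v_k$ be the front of $(\ba_*,\beta)$. Then $v_k,\dots,v_1$ is the front of $(\beta,\ba_*)$. Apply Lemma~\ref{lem:mat}(i) to the reversed walk started from $\pi$, with $\beta$ as the fixed order. Together with~\eqref{eq:path}, this gives
\[
\hat\E_\pi[C_U]=\E\Big[\hat H(\pi,v_k)+\sum_{i<k}\hat H(v_{i+1},v_i)\Big]
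=\E\Big[H(\pi,v_1)+\sum_{i<k}H(v_i,v_{i+1})\Big].
\]
Consequently
\[
\E[\ell_z(\ba_*,\beta)]=\hat\E_\pi[C_U]+\E\big[H(z,v_1)-H(\pi,v_1)\big].
\]
Since $v_1$ is the last vertex of $\ba_*$, the right-hand side is a number $c$ that does not depend on $\beta$. Now take $\ba_*$ and $\bb_z$ independent. Conditioning on $\bb_z$ shows that $\E[\ell_z(\ba_*,\bb_z)]=c$. Conditioning on $\ba_*$ shows that it equals $\E_z[C_U]$. This proves~\eqref{eq:equalise}.

For any random order $\ba$, taken independent of $\bb_z$,
\[
\max_\beta\E[\ell_z(\ba,\beta)]\ge\E[\ell_z(\ba,\bb_z)]=\E_z[C_U],
\]
and equality holds for $\ba=\ba_*$. Likewise $\min_\alpha\E[\ell_z(\alpha,\bb)]\le\E[\ell_z(\ba_*,\bb)]=\E_z[C_U]$ for any $\bb$ independent of $\ba_*$, with equality for $\bb=\bb_z$. This proves~\eqref{eq:minimax}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
The front does not depend on the chain, so $\ell_z\le L\ell'_z$. Take $\bb_z$ from the first chain and, independently, $\ba'_*$ from the second. The two equalities in~\eqref{eq:equalise} give
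\[
\E_z[C_U]=\E[\ell_z(\ba'_*,\bb_z)]\le L\,\E[\ell'_z(\ba'_*,\bb_z)]=L\,\E'_z[C_U].\qedhere
\]
\end{proof}

\subsection{Transient chains, and the proof of Theorem~\ref{thm:prob}}

A transient chain is reversed from its last visit to $U$. For $u,v\in U$, let $K(u,v)$ be the probability that the chain started at $u$ returns to $U$, and does so at $v$. By transience, $G=\sum_{t\ge0}K^t$ is finite, and $p(u,v)=G(u,v)/G(v,v)$.

Let $\mu_0$ be the possibly defective law of the first point of $U$ visited from $z$, and let $g=\mu_0G$. Thus $g(v)=p(z,v)G(v,v)>0$. Put $e(v)=1-\sum_uK(v,u)$, so that $Ge=1$. Define
\[
\hat K(v,u)=\frac{g(u)K(u,v)}{g(v)},\qquad \mu(v)=g(v)e(v).
\]
The matrix $\hat K$ is substochastic because $gK=g-\mu_0\le g$. The total mass of $\mu$ is $\mu_0Ge\le1$. Consider the chain on $U$ with initial law $\mu$ and transition matrix $\hat K$, where missing mass means killing, and mark its quantities with hats.

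Its Green function is $\hat G(v,u)=g(u)G(u,v)/g(v)$. Hence $\mu\hat G(u)=g(u)\,(Ge)(u)=g(u)$, and
\[
\hat p(\mu,u)=\frac{g(u)}{G(u,u)}=p(z,u),\qquad
\hat p(v,u)=\frac{\hat G(v,u)}{G(u,u)}=\frac{p(z,u)\,p(u,v)}{p(z,v)}.
\]
Multiplying along any sequence $v_1,\dots,v_k$ in $U$, we obtain
\begin{equation}\label{eq:prodrev}
\hat p(\mu,v_k)\prod_{i<k}\hat p(v_{i+1},v_i)=p(z,v_1)\prod_{i<k}p(v_i,v_{i+1}).
\end{equation}

Let $\rho=\Pb_z(C_U<\infty)$ and $\hat\rho=\hat\Pb_\mu(C_U<\infty)$. Both are positive, since all the hitting probabilities above are. Let $\bb^\circ$ and $\ba^\circ$ be the orders of first visits of the original and of the reversed chain, each conditioned on $C_U<\infty$, and take them independent. Apply Lemma~\ref{lem:mat}(ii) with $\lambda=0$ to both chains. By~\eqref{eq:prodrev} and the symmetry of the front, for all fixed $\alpha$ and $\beta$,
\[
\E\left[\frac1{w_z(\alpha,\bb^\circ)}\right]=\frac1\rho,\qquad
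\E\left[\frac1{w_z(\ba^\circ,\beta)}\right]=\frac1{\hat\rho}.
\]
Computing $\E[1/w_z(\ba^\circ,\bb^\circ)]$ in two ways gives $\rho=\hat\rho$. The minimax formula now follows as in the proof of Theorem~\ref{thm:main}. If $p'\ge p$, then $1/w'_z\le1/w_z$, which gives the comparison. \qed

\section{Applications}\label{sec:app}

\subsection{Concentration, and the proof of Theorem~\ref{thm:conc}}

Fix $\lambda<1/h$ and put $\psi=\lambda/(1-\lambda h)$. We start with a standard estimate for a single hitting time. For $u\in V$, $v\in U$ and real $t\ge0$, let $f(t)=\E_u[(\tau_v-t)_+]$. The Markov property at time $\lfloor t\rfloor$ gives $f(t)\le h\,\Pb_u(\tau_v>t)$. The function $f$ is Lipschitz, with $f'(t)=-\Pb_u(\tau_v>t)$ at non-integer $t$. Hence $f(t)\le H(u,v)e^{-t/h}$. By Taylor's formula,
\begin{equation}\label{eq:single}
\E_u[e^{\lambda\tau_v}]=1+\lambda H(u,v)+\lambda^2\int_0^\infty e^{\lambda t}f(t)\,dt
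\le1+\psi H(u,v)\le e^{\psi H(u,v)}.
\end{equation}
By~\eqref{eq:single} and Lemma~\ref{lem:mat}(ii), every order $\alpha$ satisfies
\[
\E_z\big[\exp\big(\lambda C_U-\psi\,\ell_z(\alpha,\bb_z)\big)\big]\le1 .
\]
Now replace $\alpha$ by $\ba_*$, independent of the walk. By Theorem~\ref{thm:main}, the conditional mean of $\ell_z(\ba_*,\bb_z)$ given the whole walk is the constant $m$. Jensen's inequality, applied conditionally on the walk, gives $\E_z[\exp(\lambda C_U-\psi m)]\le1$. This is~\eqref{eq:mgf}.

Comparing second-order terms at $\lambda=0$ gives the variance bound. For $s>0$, the choice $\lambda=(1-\sqrt{m/s})/h$ gives
\[
\psi m-\lambda s=-(\sqrt s-\sqrt m)^2/h .
\]
This $\lambda$ is positive if $s>m$ and negative if $s<m$. By Markov's inequality, $\exp(-(\sqrt s-\sqrt m)^2/h)$ bounds $\Pb_z(C_U\ge s)$ in the first case and $\Pb_z(C_U\le s)$ in the second. The case $s=0$ follows by letting $s\downarrow0$. \qed

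\begin{rem}[Optimality]\label{rem:sharp}
Fix $a>0$, and let $V=\{0,1,\dots,n\}$, $U=V\setminus\{0\}$ and $z=1$. The chain moves to $0$ with probability $a/(n\log n)$ from each state of $U$, and with probability $1-n^{-2}$ from $0$. Otherwise it moves to a uniform state of $U$. Then $h\sim n^2$ and $m\sim an^2$. Covering takes $(1+o(1))n\log n$ visits to $U$ in probability, so $C_U/h$ converges in law to a sum of a $\mathrm{Poisson}(a)$ number of independent standard exponential variables. This limit has moment generating function $\exp(a\theta/(1-\theta))$, variance $2a$, an atom $e^{-a}$ at zero and upper tail $e^{-(1+o(1))s}$. Thus no constant in Theorem~\ref{thm:conc} can be improved.
\end{rem}

\subsection{Commute times, and the proof of Theorem~\ref{thm:ray}}

Take $U=V$. Close the front of $(\alpha,\beta)$ into a tour by setting $v_0=v_{k+1}=z$, and let
\[
T(\alpha,\beta)=\sum_{i=0}^kH(v_i,v_{i+1}),\qquad D(\alpha,\beta)=\sum_{i=0}^k\kappa(v_i,v_{i+1}).
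\]
We have $T\le D$ and $D(\alpha,\beta)=D(\beta,\alpha)$. For a reversible chain $\hat H=H$, and summing~\eqref{eq:pair} around the tour gives $T=D/2$. When $\beta=\bb_z$, the vertex $v_k$ is the position of the walk at time $C_V$. So Lemma~\ref{lem:mat}(i) gives $\E_z[C^+]=\E[T(\alpha,\bb_z)]$ for every $\alpha$.

Let $\bb_z$ and $\bb'_z$ be independent orders of first visits for the two chains. Let $\theta=1/2$ if $P$ is reversible and $\theta=1$ otherwise. Then
\[
\E_z[C^+]=\E[T(\bb'_z,\bb_z)]\le\theta L\,\E[D'(\bb'_z,\bb_z)]
=2\theta L\,\E[T'(\bb_z,\bb'_z)]=2\theta L\,\E'_z[C^+],
\]
which is the main claim.

In a network, $\kappa(u,v)$ is $\sum_{x,y}c(x,y)$ times the effective resistance between $u$ and $v$, and effective resistances do not increase when a conductance increases~\cite{AF}. This gives (i).

For (ii), the walk on the underlying multigraph is $P'=(P+\hat P)/2$, and we need the known inequality $\kappa\le\kappa'$ (see~\cite{GL}). To check it, let $u\neq v$ and $f=H(\cdot,v)-H(\cdot,u)$. By~\eqref{eq:poisson},
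\[
\langle f,(I-P')f\rangle=\langle f,(I-P)f\rangle=f(u)-f(v)=\kappa(u,v).
\]
The Dirichlet principle for $P'$ gives $\kappa'(u,v)\ge(f(u)-f(v))^2/\langle f,(I-P')f\rangle=\kappa(u,v)$. \qed

\subsection{Algorithms, and the proof of Theorem~\ref{thm:alg}}

Stationary distributions, expected hitting times and hitting distributions solve linear systems, so they can be computed exactly in polynomial time. Let $r=|U|$, $m=\E_z[C_U]$ and $h_z=\max_{v\in U}H(z,v)$. Note that $h_z\le m$.

\subsubsection{A good order for the seeker}

For distinct $u,v\in U$ we have $H(z,v)\ge\Pb_z(\tau_u<\tau_v)H(u,v)$. So at least one of $H(u,v)$ and $H(v,u)$ is at most $2h_z$. Every tournament has a Hamiltonian path, which can be found by inserting vertices one at a time. We thus obtain an order $\beta=(u_1,\dots,u_r)$ with $H(u_j,u_{j+1})\le2h_z$ for all $j<r$. By the triangle inequality for $H$,
\begin{equation}\label{eq:bounded}
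H(u_i,u_j)\le2(j-i)m\quad\text{for }i<j,\qquad\text{and}\qquad\ell_z(\alpha,\beta)\le2rm\quad\text{for every }\alpha .
\end{equation}

By Theorem~\ref{thm:main} and~\eqref{eq:bounded}, the variable $\ell_z(\ba_*,\beta)$ has mean $m$ and variance at most $2rm^2$. We can sample $\ba_*$ in $r$ stages, each drawing the next vertex from the hitting distribution of the undiscovered part of $U$. With fair coins this takes polynomial time, up to an exponentially small error in total variation. Averaging $\lceil16r/\varepsilon^2\rceil$ samples and applying Chebyshev's inequality proves (i).

For (ii), let $U_j=\{u_j,\dots,u_r\}$. For $v\in U_j$, let $q_j(v)$ be the probability that $v$ is the last vertex of $U_j$ in $\ba_*$. The hider moves from $u_j$ to $v\in U_{j+1}$ exactly when $v$ is last in $U_{j+1}$ but not in $U_j$. So Theorem~\ref{thm:main} reads
\[
m=\sum_{v\in U}q_1(v)H(z,v)+\sum_{j<r}\sum_{v\in U_{j+1}}\big(q_{j+1}(v)-q_j(v)\big)H(u_j,v).
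\]
By~\eqref{eq:bounded}, an additive error $\delta$ in each $q_j(v)$ changes the right-hand side by at most $3r^3\delta m$. It therefore suffices to apply the next lemma to the reversed walk started from $\pi$, with $W=U_j\setminus\{v\}$ and $\delta=\varepsilon/(3r^3)$.

\subsubsection{The probability of being last}

\begin{lemma}\label{lem:last}
Consider an irreducible chain on at most $n$ states, whose transition matrix and initial law are rational and written with $N$ bits. Given a state $v$, a set $W$ of other states and $\delta\in(0,1/2)$, the probability $\Pb(\tau_u<\tau_v\text{ for all }u\in W)$ can be computed deterministically, with additive error at most $\delta$, in time $N^{O(1)}\exp((\log(n/\delta))^{O(1)})$.
\end{lemma}

We use the following consequence of Nisan's pseudorandom generator~\cite{Nis}. For each fixed $d$, a deterministic algorithm estimates the acceptance probability of an unbounded fan-in Boolean circuit of depth $d$ and size at most $M$, with error at most $1/M$, in time $\exp((\log M)^{O(1)})$.

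\begin{proof}
Let $\eta=\delta/(n+3)$. We first shorten the trajectory and then write the event as a circuit.

Call distinct $u,u'\in W$ \emph{twins} if both $\Pb_u(\tau_v<\tau_{u'})$ and $\Pb_{u'}(\tau_v<\tau_u)$ are less than $\eta$. Choose greedily a maximal set $W'\subseteq W$ that contains no pair of twins. Each $u\in W\setminus W'$ has a twin $u'\in W'$, and $\Pb(\tau_{u'}<\tau_v<\tau_u)\le\eta$. So replacing $W$ by $W'$ changes the probability by at most $n\eta$.

Let $(Y_t)_{t\ge0}$ list the successive visits of the chain to $W'\cup\{v\}$, with consecutive repetitions deleted, and with $v$ made absorbing. This is a Markov chain, and its initial law and transition matrix $Q$ can be computed in polynomial time. Let $u,u'\in W'$ be distinct. After a step of $Y$ from $u$ to $u'$, another such step requires the original chain to reach $u$ and then $u'$ without visiting $v$. Since $u$ and $u'$ are not twins, this has probability at most $1-\eta$. So the expected number of steps from $u$ to $u'$ is at most $1/\eta$, and the expected absorption time of $Y$ is at most $n^2/\eta$.

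Let $T$ be a power of two between $n^2/\eta^2$ and $2n^2/\eta^2$. By Markov's inequality, at the cost of a further error $\eta$ it suffices to estimate the probability of
\[
\mathcal A=\bigcap_{u\in W'}\bigcup_{t=0}^{T}\{Y_t=u\}.
\]

We generate $Y_0,\dots,Y_T$ by the familiar bisection method. First draw the pair $(Y_0,Y_T)$. Then go through the dyadic intervals $[a,a+2s]\subseteq[0,T]$ with $s\ge1$, from longest to shortest, and draw $Y_{a+s}$ from the law
\[
y\longmapsto\frac{Q^s(Y_a,y)\,Q^s(y,Y_{a+2s})}{Q^{2s}(Y_a,Y_{a+2s})}.
\]
By the Markov property this produces the correct joint law. There are $T$ draws, each with at most $n^2$ outcomes. Give each draw its own block of $b$ fair bits, rounding probabilities to multiples of $2^{-b}$ without enlarging their support. The total variation error is at most $Tn^22^{-b}$, which is at most $\eta$ for some $b=O(\log(n/\delta))$.

Each $Y_t$ is a function of the first block and of the blocks of the dyadic intervals that contain $t$ in their interior. These contain at most $b(1+\log_2T)$ bits in total. So $\{Y_t=u\}$ is a disjunction of at most $2^{b(1+\log_2T)}$ conjunctions of literals. It follows that $\mathcal A$ is computed by a circuit of depth three and size at most $M=\exp(O(\log^2(n/\delta)))$, where we may assume $M\ge1/\eta$. The circuit can be built in time polynomial in $M$ and $N$. Nisan's algorithm estimates its acceptance probability with error at most $\eta$. The total error is at most $(n+3)\eta=\delta$.
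\end{proof}

This completes the proof of Theorem~\ref{thm:alg}.

\subsection{Explicit cover times for particular hitting times}

Theorem~\ref{thm:comp} turns every solvable chain into a general estimate. We give two examples.

\subsubsection{Coupon collectors}

In random digraphs, the time needed to hit $v$ often depends little on the starting point but varies greatly with $v$~\cite{CF,CQ,CP}. Matthews' inequality does not see this variation. The following bound does, and it requires no mixing or independence estimate.

\begin{cor}
Let $z\notin U$, and let $a$, $b$ and $(h_v)_{v\in U}$ be positive numbers. Suppose that $ah_v\le H(u,v)\le bh_v$ for all $v\in U$ and all $u\in U\cup\{z\}$ other than $v$. If $(\xi_v)_{v\in U}$ are independent standard exponential variables, then
\[
a\,\E\Big[\max_{v\in U}h_v\xi_v\Big]\le\E_z[C_U]\le b\,\E\Big[\max_{v\in U}h_v\xi_v\Big].
\]
\end{cor}

\begin{proof}
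Choose $B>\sum_v1/h_v$. Consider the chain on $U\cup\{z\}$ that jumps, from any state, to $v\in U$ with probability $1/(Bh_v)$, and otherwise to $z$. It has $H'(u,v)=Bh_v$ for $u\ne v$. Making its steps at the times of a rate one Poisson process does not change expectations, and makes the hitting times of the vertices of $U$ independent exponential variables. So $\E'_z[C_U]=B\,\E[\max_vh_v\xi_v]$. Now apply Theorem~\ref{thm:comp} in both directions.
\end{proof}

For instance, if a sequence of strongly connected digraphs has $H(u,v)\sim1/\pi(v)$ uniformly over $u\ne v$, then $\E_z[C_V]\sim\E[\max_{v\ne z}\xi_v/\pi(v)]$.

\subsubsection{A toy example}

Let $q=\exp(-\sqrt{\log n})$. Consider the walk on $\mathbb Z/n\mathbb Z$ that advances by $j\ge1$ with probability $(1-q)q^{j-1}$. Its lift to $\mathbb Z$, started at $0$, visits each positive integer independently with probability $1-q$. So a residue $d\in\{1,\dots,n-1\}$ is first visited at position $d+n\Gamma_d$, where the $\Gamma_d$ are independent and $\Pb(\Gamma_d\ge j)=q^j$. By Wald's identity,
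\[
H(u,u+d)=(1-q)d+qn,\qquad \tcov=(1-q)\,\E\Big[\max_d\,(d+n\Gamma_d)\Big]\sim n\sqrt{\log n}.
\]

The classical estimates miss this order of magnitude. Matthews' upper bound has order $n\log n$. So does the Gaussian expression of~\cite{DLP}, since all commute times equal $(1+q)n$. Matthews' lower bound is $O(n)$ for every subset of vertices, because any $k\ge2$ vertices include a pair with $H(u,v)\le n/k+qn$. By Theorem~\ref{thm:comp}, every chain whose hitting times are within a constant factor of these has cover time of order $n\sqrt{\log n}$.

\end{document}
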